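\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assA}{Assumption (A)}
\newtheorem*{assM}{Assumption (M)}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\P{{\mathbb P}}
\def\W{{\mathbb W}}
\def\ent{{\mathbb H}}
\def\F{{\mathcal F}}
\def\A{{\mathcal A}}
\def\V{{\mathcal V}}
\def\K{{\mathcal K}}
\def\L{{\mathcal L}}
\def\oc{\overline c}
\def\uc{\underline c}
\def\eps{\epsilon}
\def\bl{{\mathbf l}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title[The sharp horizon for chaos in mean field games]{The sharp horizon for propagation of chaos in mean field games}
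\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the longest horizon over which all closed-loop Nash equilibria of an $n$-player stochastic differential game are described by the mean field game. For games on the torus with quadratic control cost, a general nonlinear coupling, and discount rate $r$, there is a sharp threshold at $r\log n=\lambda_c$, where $\lambda_c$ is the minmax cost minus the value of the ergodic mean field control problem. Above the threshold, the players in any equilibrium approximately best respond to the empirical measure, and under Lasry--Lions monotonicity propagation of chaos holds at a polynomial rate. Below it the mean field limit fails, with or without monotonicity: exact equilibria realize a continuum of costs, down to the social optimum. The proofs combine an exponential inequality for continuation costs with an explicit invariant set, and do not use the master equation.
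\end{abstract}

\maketitle

\section{Introduction}

We consider $n$ players who steer diffusions on the torus $\T^d=\R^d/\mathbb Z^d$,
\begin{equation}\label{eq:dyn}
dX^i_t=\alpha^i_t\,dt+dB^i_t,\qquad i=1,\dots,n,\qquad m^n_t=\frac1n\sum_{i=1}^n\delta_{X^i_t},
\end{equation}
where $B^1,\dots,B^n$ are independent Brownian motions. Player $i$ observes the past of all $n$ trajectories and chooses $\alpha^i$ to minimize
\begin{equation}\label{eq:cost}
J^i(\alpha)=\E\int_0^\infty re^{-rt}\Big(\frac12|\alpha^i_t|^2+f(X^i_t,m^n_t)\Big)dt .
\end{equation}
The discount rate $r>0$ sets the effective horizon $1/r$. Mean field game theory \cite{LL} predicts that for large $n$ each player acts as if the population did not react to her. The \emph{convergence problem} asks whether the Nash equilibria really behave in this way. The known answers depend on the order of the limits.
\begin{enumerate}
\item \emph{Fixed horizon.} The prediction is correct. Closed-loop equilibria accumulate only at weak mean field equilibria \cite{Lacker20}, and there are rates when the master equation has a smooth solution \cite{CDLL}. In the smooth case, Arnese and Lacker \cite{AL} recently obtained the sharp rate $k/n$ for the law of $k$ players.
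\item \emph{Infinite patience.} The prediction can be wrong. Cardaliaguet and Rainer \cite{CR} found games with long-run average cost and a unique mean field equilibrium, whose $n$-player equilibrium costs have a continuum of limits.
\end{enumerate}

For uncontrolled diffusions, sharp propagation of chaos becomes uniform in time under suitable stability conditions \cite{LLF,AL}. For games, Lasry--Lions monotonicity makes the limiting system exponentially stable \cite{CP}, but (2) warns that stability of the limit is not enough. This leaves open how long a horizon the mean field approximation can cover for a given number of players.

In this paper we show that the answer is logarithmic in $n$, and we find the exact constant. Let $\oc$ be the highest long-run cost that the population can force on a single player, and let $\uc$ be the lowest long-run cost per player that a central planner can achieve. Then the transition occurs at
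\begin{equation}\label{eq:threshold}
r\log n=\lambda_c:=\oc-\uc .
\end{equation}
If $r\log n$ stays above $\lambda_c$, every equilibrium is of mean field type (Theorem \ref{th:mf}). If it stays below, there are exact equilibria with any prescribed costs in an interval reaching down to $\uc$ (Theorem \ref{th:folk}). Thus the mean field \emph{control} problem, usually viewed as a separate cooperative model, becomes a limit of the noncooperative game once the horizon exceeds $\lambda_c^{-1}\log n$.

A heuristic explains \eqref{eq:threshold}. Among $n$ obedient players, some will by chance produce any trajectory pattern whose relative entropy is below $\log n$. The population cannot punish all such patterns, because it can act on a player only through $m^n_t$. With quadratic costs, the gain from ignoring a prescribed behavior matches the relative entropy of the deviation. A deviator can therefore gain about $\log n$ before anyone reacts, and the largest available penalty is $\lambda_c/r$.

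Our proof of the first half compares the continuation cost of player $i$ with that of an outsider who faces the same flow $m^n$ but is ignored by everyone. Call the difference $D^i_t$. For $\theta>1$, the average $S_t=\frac1n\sum_ie^{\theta D^i_t}$ satisfies an inequality of the form
\begin{equation}\label{eq:introS}
dS_t\ge\Big(r(S_t-1)-CS_t\big(\sqrt{p_tV_t}+p_tV_t\big)\Big)dt+d(\text{martingale}).
\end{equation}
Here $V_t$ is the total squared influence of the players on the outsider, which is controlled uniformly in $n$, and $p_t$ is the largest share of one player in $S_t$. The condition $r\log n>\lambda_c$ is what makes $p_t$ small, and then \eqref{eq:introS} keeps $S_t$ from rising above $1+o(1)$.

The second half is harder, because we want exact equilibria. Punishing the first player who fails a statistical test does not suffice. Each player would lower her effort until she had an appreciable chance of failing, and then one of the $n$ would fail. In our equilibria, a player with a bad record is instead expected to pay a \emph{fine} by exerting useless effort. Unpaid fines grow, and only very large ones bring a collective punishment. We encode this in an explicit set of continuation costs in $\R^n$ and prove that the set is invariant.

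\section{Results}

\subsection{The game and its mean field limit}

We write $|x|$ for the distance from $x\in\T^d$ to $0$, $\W_1$ for the Wasserstein distance on $\mathcal P(\T^d)$, and $\ent$ for relative entropy. For a law $\nu$ on path space, $\nu[T]$ is its restriction to $[0,T]$. For $x\in(\T^d)^n$ we set $m_x=\frac1n\sum_j\delta_{x_j}$ and $f_i(x)=f(x_i,m_x)$.

Fix an initial state $x\in(\T^d)^n$. Let $X$ be the canonical process on $C([0,\infty);(\T^d)^n)$, with filtration $(\F_t)$. A \emph{strategy} is a bounded progressively measurable $\R^d$-valued process; no common bound is imposed. By Girsanov's theorem, a profile $\alpha=(\alpha^1,\dots,\alpha^n)$ determines a unique law $\P^\alpha$ under which $X_0=x$ and \eqref{eq:dyn} holds. These laws are equivalent on each $\F_t$, and we identify processes that agree up to these common null sets. We write $\E_t$ for conditional expectation given $\F_t$. The profile is a \emph{Nash equilibrium} if $J^i(\alpha)\le J^i(\beta,\alpha^{-i})$ for every $i$ and every strategy $\beta$. No symmetry or Markov property is required.

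Given a profile, the value of the \emph{outsider} is
\begin{equation}\label{eq:outsider}
u_t(z)=\essinf_\beta\E_t\int_t^\infty e^{-r(s-t)}\Big(\frac12|\beta_s|^2+f(\xi_s,m^n_s)\Big)ds,\qquad d\xi_s=\beta_sds+dB^0_s,\quad \xi_t=z .
\end{equation}
Here $X$ has law $\P^\alpha$, $B^0$ is an independent Brownian motion, and $\beta$ is bounded and adapted to $(X,B^0)$. Lemma \ref{le:outsider} shows that $u_t$ is smooth and that $-\nabla u_t$ is an optimal feedback. The mean field game system is
\begin{equation}\label{eq:MFG}
\begin{split}
-\partial_tu^*+ru^*-\tfrac12\Delta u^*+\tfrac12|\nabla u^*|^2&=f(\cdot,\mu^*_t),\\
\partial_t\mu^*-\tfrac12\Delta\mu^*-\dv(\mu^*\nabla u^*)&=0,\qquad \mu^*_0=m_x ,
\end{split}
\end{equation}
with $u^*$ a classical solution such that $u^*$ and $\nabla u^*$ are bounded. We let $\mu^z$ be the law of the diffusion with drift $-\nabla u^*$ started from $z$, and $J^*=r\int u^*_0\,dm_x$ the mean field cost.

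It remains to define the two constants in \eqref{eq:threshold}. Put $\bar f(z)=\sup_mf(z,m)$. The \emph{minmax cost} $\oc$ is the lowest eigenvalue of $-\frac12\Delta+\bar f$. Writing the ground state as $e^{-\varphi}$, we have $\varphi\in C^2(\T^d)$ and
\begin{equation}\label{eq:phi}
\tfrac12\Delta\varphi-\tfrac12|\nabla\varphi|^2+\bar f=\oc .
\end{equation}
Next, let $a(t,z)$ be a smooth drift, periodic in time with some period $\tau$. Let $\mu_t$ be the unique $\tau$-periodic flow of probability densities solving $\partial_t\mu=\frac12\Delta\mu-\dv(a\mu)$. The \emph{social optimum}, or ergodic mean field control value, is
\begin{equation}\label{eq:uc}
\uc=\inf_{\tau,a}c(a),\qquad c(a)=\frac1\tau\int_0^\tau\!\!\int\Big(\frac12|a(t,z)|^2+f(z,\mu_t)\Big)\mu_t(dz)\,dt .
\end{equation}
Taking $a$ close to $-\nabla\varphi$ shows that $\lambda_c=\oc-\uc\ge0$.

\subsection{Assumptions and main results}

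The first assumption is always in force. The second is used only to identify the limit.

\begin{assA}
For every $k$ we have $\sup_m\|f(\cdot,m)\|_{C^k}<\infty$, and there is $K>0$ such that $|f(z,m)-f(z,m')|\le K\W_1(m,m')$ for all $z,m,m'$.
\end{assA}

\begin{assM}
For all $m,m'$ we have $\int\big(f(\cdot,m)-f(\cdot,m')\big)\,d(m-m')\ge0$.
\end{assM}

Under both assumptions \eqref{eq:MFG} is well posed by standard arguments \cite{LL,CP}. Our first theorem covers horizons up to the threshold.

\begin{theorem}\label{th:mf}
For every $\eps>0$ there are $C,\gamma>0$, depending only on $\eps$, $d$ and $f$, with the following property. Let $r\in(0,1]$ and $n$ satisfy
\[
r\log n\ge\lambda_c+\eps ,
\]
and let $\alpha$ be any Nash equilibrium from any initial state $x$.
\begin{enumerate}
\item The players approximately best respond to the empirical measure:
\[
\frac1n\sum_{i=1}^n\E\int_0^\infty e^{-rt}\big|\alpha^i_t+\nabla u_t(X^i_t)\big|^2dt\le Cn^{-\gamma}.
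\]
\item If \textup{(M)} holds, then for every $T>0$,
\[
\frac1n\ent\Big(\P^\alpha[T]\,\Big\|\,\bigotimes_{i=1}^n\mu^{x_i}[T]\Big)\le Ce^{rT}n^{-\gamma},\qquad
\Big|\frac1n\sum_{i=1}^nJ^i(\alpha)-J^*\Big|\le Cn^{-\gamma}.
\]
\end{enumerate}
\end{theorem}

By superadditivity of entropy, (2) gives the bound $Cke^{rT}n^{-\gamma}$ for the law of $k$ players, on average over the choice of the $k$ players. The second theorem shows that the condition on $r$ cannot be weakened.

\begin{theorem}\label{th:folk}
Let $r=r_n$ satisfy $r_n\log n\to\lambda\in[0,\lambda_c)$, and let $I$ be a compact subinterval of $(\uc,\oc-\lambda)$. For all large $n$, every initial state and every vector $(j_1,\dots,j_n)\in I^n$, there is a Nash equilibrium $\alpha$ with $J^i(\alpha)=j_i$ for all $i$.
\end{theorem}

These equilibria are exact, use pure strategies, and need no public randomization. By \eqref{eq:subgame} below, they remain equilibria after almost every history.

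\begin{corollary}\label{co:main}
Let $r_n\in(0,1]$ satisfy $r_n\log n\to\lambda\in[0,\infty]$. Fix any initial states, and let $\mathcal J_n$ be the set of average costs $\frac1n\sum_iJ^i(\alpha)$ of Nash equilibria.
\begin{enumerate}
\item If $\lambda>\lambda_c$ and \textup{(M)} holds, then $\operatorname{diam}\mathcal J_n\to0$.
\item If $\lambda<\lambda_c$, then $\liminf\operatorname{diam}\mathcal J_n\ge\lambda_c-\lambda$ and $\inf\mathcal J_n\to\uc$.
\item If $\lambda=0<\lambda_c$, then $\mathcal J_n\to[\uc,\oc]$ in Hausdorff distance.
\end{enumerate}
\end{corollary}
\begin{proof}
Combine the two theorems with the a priori bounds of Lemma \ref{le:bounds}.
\end{proof}

\subsection{Comments on the assumptions}

The coupling need not be pairwise, small, or differentiable in the measure. Unit noise is a normalization. If $dB^i$ is replaced by $\sigma dB^i$, a change of time turns the threshold into $\sigma^2r\log n=\oc-\uc$, with both constants computed at noise level $\sigma$.

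The quadratic cost and the absence of a common bound on strategies are used in an essential way. In particular, the bound on the strategies of Theorem \ref{th:folk} depends on $n$. We do not treat other control costs, common noise, or the critical case $\lambda=\lambda_c$.

The exponent $\gamma$ is not optimized, and for a fixed horizon it is far from the sharp rate of \cite{AL}. Theorem \ref{th:mf} is sharp in its range of horizons, and it applies to all equilibria. The equilibria of Theorem \ref{th:folk} have memory. That theorem makes no claim about the Markovian equilibria obtained from the Nash system \cite{BF}.

\subsection{Two examples} In both examples $d=1$, $b>0$, and (M) holds.

\begin{example}[A public good]
Let $f(z,m)=-b\int\cos(2\pi y)\,m(dy)$. In the mean field game nobody exerts effort, and $J^*\to0$ as $r\to0$. Here $\oc=b$, while $\uc<0$ is the lowest eigenvalue of $-\frac12\Delta-b\cos(2\pi\cdot)$. Let $r\to0$. If $r\log n\to\lambda>b+|\uc|$, the average cost of every equilibrium tends to $0$. If $\lambda<b+|\uc|$, some equilibria are asymptotically efficient.
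\end{example}

\begin{example}[Crowd aversion]
Let $f(z,m)=b\int\cos(2\pi(z-y))\,m(dy)$. Then $\int f(\cdot,m)\,dm\ge0$, with equality at the uniform law, so $\uc=0$. Also $\bar f\equiv b$, so $\lambda_c=b$. For $\lambda<b$, every cost in $(0,b-\lambda)$ occurs in equilibrium. The threat behind these equilibria is that the crowd chases one player.
\end{example}

\subsection{Related literature}

The closest results are the two endpoints \cite{Lacker20} and \cite{CR} described in the introduction. The first was extended to common noise in \cite{LLF2,Djete}, still on a fixed horizon. Ergodic games in which each player sees only her own state do converge to the mean field game \cite{LL,Feleqi}, since punishments are then impossible. We know of no earlier work that locates the transition between the two behaviors for closed-loop equilibria.

Several of our tools come from repeated games. Building equilibria from invariant, or self-generating, sets of continuation values is due to Abreu, Pearce and Stacchetti \cite{APS}. Fudenberg, Levine and Maskin \cite{FLM} proved a folk theorem by moving these values tangentially to the boundary. Sannikov \cite{Sannikov} developed the continuous-time theory; see also \cite{BFrei}. Lemmas \ref{le:char} and \ref{le:inv} adapt these ideas. Those folk theorems fix $n$ and send $r\to0$, so they do not give the dependence on $n$ that we need.

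The principle that few players can influence a bounded noisy outcome appears in \cite{FLP,AS}, and our bound on $V_t$ is a version of it. Sugaya and Wolitzky \cite{SW} study the joint limit of many players and high patience in discrete-time repeated games. There, punishments may be aimed at many players separately, and a factor $\log n$ separates the necessary condition for cooperation from the sufficient one. In our setting all rewards and punishments pass through the empirical measure, and the logarithm is the true threshold.

The outsider's equation is a stochastic Hamilton--Jacobi equation in the sense of Peng \cite{Peng}. The pathwise comparison in Appendix \ref{ap:social} is a crude relative of the shadow flows of Munoz \cite{Munoz}.

\subsection{Outline}

Section \ref{se:mf} proves Theorem \ref{th:mf}. Section \ref{se:inv} constructs the invariant set and proves Theorem \ref{th:folk}, pending a boundary estimate that occupies Section \ref{se:bdry}. Two appendices contain auxiliary proofs. Adding a constant to $f$ shifts all costs equally, so we assume from now on that $f\ge0$.

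\section{The mean field regime via an exponential inequality}\label{se:mf}

\subsection{Continuation costs}

The following equation for $Y\in\R^n$ and $Z^{ij}\in\R^d$ is central to both theorems:
\begin{equation}\label{eq:Y}
dY^i_t=\Big(rY^i_t-\frac12|\alpha^i_t|^2-f_i(X_t)\Big)dt+\sum_{j=1}^nZ^{ij}_t\cdot(dX^j_t-\alpha^j_tdt),\qquad i=1,\dots,n .
\end{equation}

\begin{lemma}\label{le:char}
A profile $\alpha$ is a Nash equilibrium if and only if \eqref{eq:Y} has an adapted solution with $Y$ bounded and $Z^{ii}=-\alpha^i$ for all $i$. In that case $J^i(\alpha)=rY^i_0$. Moreover, for every strategy $\beta$ of player $i$,
\begin{equation}\label{eq:subgame}
Y^i_t\le\E^{\beta,\alpha^{-i}}_t\int_t^\infty e^{-r(s-t)}\Big(\frac12|\beta_s|^2+f_i(X_s)\Big)ds ,
\end{equation}
with equality for $\beta=\alpha^i$.
\end{lemma}
\begin{proof}
Let $(Y,Z)$ solve \eqref{eq:Y} with $Y$ bounded, and let $\beta$ be a strategy such that $Z^{ii}\cdot(\beta-\alpha^i)$ is bounded. Apply It\^o's formula to $e^{-rt}Y^i_t$ under $\P^{\beta,\alpha^{-i}}$. The local martingale part is bounded on bounded intervals, so the right side of \eqref{eq:subgame} equals
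\begin{equation}\label{eq:verif}
Y^i_t+\frac12\E^{\beta,\alpha^{-i}}_t\int_t^\infty e^{-r(s-t)}\big(|\beta_s+Z^{ii}_s|^2-|\alpha^i_s+Z^{ii}_s|^2\big)ds .
\end{equation}
If $Z^{ii}=-\alpha^i$, this gives \eqref{eq:subgame} and the Nash property.

Conversely, let $\alpha$ be an equilibrium, and define $Y^i$ by equality in \eqref{eq:subgame} with $\beta=\alpha^i$. The martingale representation property is preserved by Girsanov's transformation, so \eqref{eq:Y} holds for some $Z$. Take $\beta=-Z^{ii}$ where $|Z^{ii}|\le R$, and $\beta=\alpha^i$ elsewhere. By \eqref{eq:verif} at $t=0$, this deviation is profitable unless $Z^{ii}=-\alpha^i$ a.e.\ on $\{|Z^{ii}|\le R\}$. Let $R\to\infty$.
\end{proof}

The constants $\oc$ and $\uc$ enter the proof of Theorem \ref{th:mf} only through the next lemma.

\begin{lemma}\label{le:bounds}
For every $\eps>0$ there are $C$ and $n_0$ such that, for $n\ge n_0$ and $r\le1$, every equilibrium satisfies, a.s.\ for all $t$,
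\[
\max_iY^i_t\le\frac{\oc}r+C,\qquad \frac1n\sum_{i=1}^nY^i_t\ge\frac{\uc-\eps}r-C .
\]
\end{lemma}
\begin{proof}
Use \eqref{eq:subgame} with $\beta=-\nabla\varphi(X^i)$. By \eqref{eq:phi}, the running cost is at most $\oc-(\frac12\Delta\varphi+\beta\cdot\nabla\varphi)(X^i)$, and It\^o's formula gives the first bound.

For the second we may assume $\uc>\eps$. In Appendix \ref{ap:social} we find $T$ and $n_0$ such that, for $n\ge n_0$, every profile and every $t$,
\begin{equation}\label{eq:block}
\E_t\int_t^{t+T}\frac1n\sum_{i=1}^n\Big(\frac12|\alpha^i_s|^2+f_i(X_s)\Big)ds\ge T(\uc-\eps).
\end{equation}
Running costs are nonnegative. Summing over consecutive blocks, the average of the $Y^i_t$ is at least $T(\uc-\eps)/(e^{rT}-1)\ge(\uc-\eps)(\frac1r-\frac T2)$.
\end{proof}

\subsection{The outsider's value}

The next lemma is proved in Appendix \ref{ap:outsider}. Its constants do not depend on $n$, $r$ or the profile.

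\begin{lemma}\label{le:outsider}
Let $r\le1$ and let $\alpha$ be any profile. The value \eqref{eq:outsider} has a smooth version with $0\le ru_t\le C$ and $\|\nabla u_t\|_{C^k}\le C_k$ for all $k$, and the feedback $-\nabla u_t$ is optimal. There are adapted random vector fields $v^1,\dots,v^n$ on $\T^d$ such that
\begin{equation}\label{eq:wentzell}
d\big[u_t(X^i_t)\big]=\Big(ru_t+\frac12|\nabla u_t|^2+\alpha^i_t\cdot\nabla u_t+\dv v^i_t-f(\cdot,m^n_t)\Big)dt+\nabla u_t\cdot dB^i_t+\sum_jv^j_t\cdot dB^j_t ,
\end{equation}
where the functions on the right are evaluated at $X^i_t$. Finally, $V_t=\sum_j\|v^j_t\|_{C^1}^2$ satisfies
\begin{equation}\label{eq:influence}
\E_t\int_t^\infty e^{-r(s-t)}V_s\,ds\le\frac C{r^2}.
\end{equation}
\end{lemma}

\subsection{Proof of Theorem \ref{th:mf}}

Note that $1/r\le\eps^{-1}\log n$. Deviating to $0$ shows that $J^i(\alpha)\le\|f\|_\infty$. Hence the claims hold for bounded $n$ after enlarging $C$, and we may take $n$ large. Define
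\[
D^i_t=Y^i_t-u_t(X^i_t),\qquad \bar D_t=\frac1n\sum_iD^i_t,\qquad \beta^i_t=\alpha^i_t+\nabla u_t(X^i_t).
\]
Subtract \eqref{eq:wentzell} from \eqref{eq:Y} and use $Z^{ii}=-\alpha^i$. We obtain
\begin{equation}\label{eq:D}
dD^i_t=\Big(rD^i_t-\frac12|\beta^i_t|^2-\dv v^i_t(X^i_t)\Big)dt+\sum_j\zeta^{ij}_t\cdot dB^j_t,\qquad \zeta^{ii}_t=-\beta^i_t-v^i_t(X^i_t).
\end{equation}

\emph{Step 1: no player carries much weight.} Choose $\theta>1$ with $\theta(\lambda_c+\eps/3)\le\lambda_c+\eps/2$, and set
\[
S_t=\frac1n\sum_ie^{\theta D^i_t},\qquad p^i_t=\frac{e^{\theta D^i_t}}{nS_t}.
\]
Lemma \ref{le:bounds} and the bound on $\nabla u$ give $D^i_t-\bar D_t\le(\lambda_c+\eps/3)/r+C$. By Jensen's inequality $S_t\ge e^{\theta\bar D_t}$, and so
\begin{equation}\label{eq:deloc}
p^i_t\le\frac Cn\exp\Big(\frac{\lambda_c+\eps/2}r\Big)\le Cn^{-\eps/(2\lambda_c+2\eps)}=:\delta .
\end{equation}

\emph{Step 2: the exponential inequality.} For all vectors $\beta,v$,
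\[
\frac\theta2|\beta+v|^2-\frac12|\beta|^2\ge-\frac{\theta}{2(\theta-1)}|v|^2 .
\]
Discarding the terms $|\zeta^{ij}|^2$ with $j\ne i$ in It\^o's formula, we see that the drift of $e^{\theta D^i}$ is at least
\[
\theta e^{\theta D^i}\Big(rD^i-C\|v^i\|_{C^1}-C\|v^i\|_{C^1}^2\Big).
\]
Now use $ze^z\ge e^z-1$, together with $\sum_ip^i\|v^i\|^2_{C^1}\le\delta V$ and $\sum_ip^i\|v^i\|_{C^1}\le\sqrt{\delta V}$. The drift of $S$ is then at least $r(S-1)-CS(\sqrt{\delta V}+\delta V)$.

Each $D^i$ is bounded, so the essential supremum $S^*$ of $S_t$ over all times and histories is finite. Integrating $e^{-rt}(S_t-1)$ and using \eqref{eq:influence} gives
\[
S_t-1\le CS^*\,\E_t\int_t^\infty e^{-r(s-t)}\big(\sqrt{\delta V_s}+\delta V_s\big)ds\le CS^*\Big(\frac{\sqrt\delta}{r^{3/2}}+\frac\delta{r^2}\Big)\le CS^*n^{-\gamma}
\]
for some $\gamma\in(0,1/4)$. The last step uses \eqref{eq:deloc} and $1/r\le\eps^{-1}\log n$. Take the supremum on the left and absorb the right side, which is possible for large $n$. This yields $S^*\le1+Cn^{-\gamma}$, and therefore
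\begin{equation}\label{eq:Dbar}
\bar D_0\le\theta^{-1}\log S_0\le Cn^{-\gamma}.
\end{equation}

\emph{Step 3: proof of (1).} By \eqref{eq:D},
\[
\bar D_0=\E\int_0^\infty e^{-rt}\frac1n\sum_i\Big(\frac12|\beta^i_t|^2+\dv v^i_t(X^i_t)\Big)dt .
\]
The average of the divergence terms is at most $C\sqrt{V_t/n}$ in absolute value. By \eqref{eq:influence} it contributes at most $Cn^{-1/2}r^{-3/2}$. Thus (1) follows from \eqref{eq:Dbar}.

\emph{Step 4: proof of (2).} Write $g_t=f(\cdot,m^n_t)-f(\cdot,\mu^*_t)$ and
\[
\mathcal R=\frac1n\sum_i\E\int_0^\infty e^{-rt}|\alpha^i_t+\nabla u^*_t(X^i_t)|^2dt .
\]
It\^o's formula for $e^{-rt}u^*_t(X^i_t)$ gives
\begin{equation}\label{eq:dual1}
\frac1n\sum_iY^i_0=\int u^*_0\,dm_x+\frac{\mathcal R}2+\E\int_0^\infty e^{-rt}\int g_t\,dm^n_t\,dt .
\end{equation}
The outsider may use the feedback $-\nabla u^*$. If she starts from $m_x$, her state then has law $\mu^*_t$ and is independent of $X$. Hence
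\[
\int u_0\,dm_x\le\int u^*_0\,dm_x+\E\int_0^\infty e^{-rt}\int g_t\,d\mu^*_t\,dt .
\]
Subtracting and using (M), we get $\mathcal R\le2\bar D_0\le Cn^{-\gamma}$. By Girsanov's theorem, the relative entropy in (2) equals $\frac12\sum_i\E\int_0^T|\alpha^i_t+\nabla u^*_t(X^i_t)|^2dt\le\frac n2e^{rT}\mathcal R$. This is the first claim.

For the second we use Marton's inequality \cite{Marton}: if $Q$ is a product of $n$ measures, then $P$ and $Q$ admit a coupling in which the expected fraction of differing coordinates is at most $(\ent(P\|Q)/2n)^{1/2}$. Independent particles with laws $\mu^{x_i}_t$ have mean empirical measure $\mu^*_t$. A partition into cubes of side $n^{-1/(d+2)}$ bounds the expected $\W_1$ distance between their empirical measure and $\mu^*_t$ by $Cn^{-1/(d+2)}$. Therefore
\[
\E\W_1(m^n_t,\mu^*_t)\le Ce^{rt/2}n^{-\gamma/2}+Cn^{-1/(d+2)}.
\]
Since $|g_t|\le K\W_1(m^n_t,\mu^*_t)$, multiplying \eqref{eq:dual1} by $r$ and decreasing $\gamma$ completes the proof. \qed

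\section{Equilibria from invariant sets}\label{se:inv}

By Lemma \ref{le:char}, we can build an equilibrium by running \eqref{eq:Y} forward in time. We set $\alpha^i=-Z^{ii}$ and must choose $Z$ so that $Y$ stays bounded.

\subsection{An invariance criterion}

Fix $\tau>0$ and let $E=(\R/\tau\mathbb Z)\times(\T^d)^n\times\R^n$, with points $e=(t,x,y)$. For $\alpha\in(\R^d)^n$ put
\[
\L^\alpha=\partial_t+\sum_j\big(\tfrac12\Delta_j+\alpha^j\cdot\nabla_j\big),
\]
where $\nabla_j$ and $\Delta_j$ act on $x_j$. Let $\Phi$ be $C^1$ in $t$ and $C^2$ in $(x,y)$. For a matrix $Z\in(\R^d)^{n\times n}$, and with $\alpha^j=-Z^{jj}$, define
\begin{align*}
\V^Z_j\Phi&=\nabla_j\Phi+\sum_i\partial_{y_i}\Phi\,Z^{ij},\\
\A^Z\Phi&=\L^\alpha\Phi+\sum_i\partial_{y_i}\Phi\Big(ry_i-\frac12|\alpha^i|^2-f_i\Big)+\sum_{i,j}Z^{ij}\cdot\nabla_j\partial_{y_i}\Phi+\frac12\sum_{i,k,j}\partial_{y_i}\partial_{y_k}\Phi\;Z^{ij}\cdot Z^{kj}.
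\end{align*}
Along \eqref{eq:Y} we have $d\Phi=\A^Z\Phi\,dt+\sum_j\V^Z_j\Phi\cdot(dX^j-\alpha^jdt)$. We call $Z$ \emph{inward} for $\Phi$ at $e$ if
\[
\nabla_y\Phi(e)\ne0,\qquad \V^Z_j\Phi(e)=0\ \text{ for all }j,\qquad \A^Z\Phi(e)<0 .
\]

\begin{lemma}\label{le:inv}
Let $\Phi=\min_\bl\Phi_\bl$ be the minimum of finitely many functions as above, and suppose $\K=\{\Phi\le0\}$ is compact. Suppose that $\Phi_\bl$ has an inward matrix at $e$ whenever $\Phi_\bl(e)=\Phi(e)=0$. Then for every $(0,x,y)\in\K$ there is a Nash equilibrium from $x$ with costs $ry$.
\end{lemma}
\begin{proof}
Let $\K_\bl=\{\Phi_\bl=\Phi\le0\}$. To each $e\in\K_\bl$ we attach a closed ball centered at $e$, and a matrix field $\widetilde Z$ on this ball which is continuous and Lipschitz in $y$. If $\Phi_\bl(e)<0$, take $\widetilde Z=0$ and a ball on which $\Phi_\bl<0$. Otherwise, let $Z$ be inward at $e$ and set
\[
\widetilde Z^{ij}=Z^{ij}-\frac{\partial_{y_i}\Phi_\bl}{|\nabla_y\Phi_\bl|^2}\,\V^Z_j\Phi_\bl .
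\]
Then $\widetilde Z(e)=Z$, and on a small ball $\V^{\widetilde Z}_j\Phi_\bl=0$ and $\A^{\widetilde Z}\Phi_\bl\le0$. Cover each compact set $\K_\bl$ by finitely many of the concentric open balls of half the radius.

Work under Wiener measure. From a point of $\K$, select the first $\bl$ such that the point is in $\K_\bl$, and the first half-size ball of that cover which contains it. Solve \eqref{eq:Y} with the corresponding $\widetilde Z$ and $\alpha^j=-\widetilde Z^{jj}$, until $(t,X_t,Y_t)$ reaches the boundary of the full ball. The solution is strong, and it keeps $\Phi_\bl\le0$, so it stays in $\K$. Then repeat.

The coefficients are uniformly bounded, and each step moves the state by at least a fixed distance. If the switching times had a finite limit, the state would converge at that time, which is a contradiction. We obtain bounded strategies and a bounded solution of \eqref{eq:Y} with $Z^{ii}=-\alpha^i$, and Lemma \ref{le:char} applies.
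\end{proof}

\subsection{Cooperation and punishment}

The constants $\uc$ and $\oc$ are long-run averages. The next two lemmas provide correctors that turn them into pointwise statements. For a drift $a$ as in \eqref{eq:uc}, we write $a_j=a(t,x_j)$ and $\mathbf a=(a_1,\dots,a_n)$.

\begin{lemma}\label{le:coop}
Let $a$ be smooth and $\tau$-periodic. There are numbers $c_n\to c(a)$ and $\tau$-periodic $C^{1,2}$ functions $\chi_i(t,x)$ such that
\[
\tfrac12|a_i|^2+f_i+\L^{\mathbf a}\chi_i=c_n,\qquad |\chi_i|+|\nabla_i\chi_i|+n\max_{j\ne i}|\nabla_j\chi_i|\le C ,
\]
with $C$ independent of $n$.
\end{lemma}
\begin{proof}
Let $P_{t,s}$ be the transition operators of the diffusion on $\T^d$ with drift $a$. By Doeblin's condition and the standard gradient estimate, $P_{t,s}$ multiplies Lipschitz constants by at most $Ce^{-c(s-t)}$, for some $c>0$. Put $\ell_i(s,x)=\frac12|a(s,x_i)|^2+f_i(x)$ and $\bar\ell(s)=\int\ell_i(s,\cdot)\,d\mu_s^{\otimes n}$. Let $c_n$ be the mean of $\bar\ell$ over a period. The law of large numbers gives $c_n\to c(a)$. Define
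\[
\chi_i(t,\cdot)=\int_t^\infty\big(P_{t,s}^{\otimes n}\ell_i(s,\cdot)-\bar\ell(s)\big)ds+\int_0^t(c_n-\bar\ell(s))\,ds .
\]
The first integrand is $Ce^{-c(s-t)}$-Lipschitz in $x_i$ and $Cn^{-1}e^{-c(s-t)}$-Lipschitz in each other variable. It has mean zero under $\mu_t^{\otimes n}$, so it is also bounded by $Ce^{-c(s-t)}$. This gives the bounds. The equation follows from Duhamel's formula, and the regularity from Schauder theory, since $\ell_i$ is Lipschitz.
\end{proof}

\begin{lemma}\label{le:punish}
Let $\eps>0$. There are a constant $C$ and a finite set $\mathsf L$ with the following property. For all large $n$, there are $C^2$ functions $\rho^l_i(x)$ and vector fields $b^l_j(x)$, for $l\in\mathsf L$ and $1\le i,j\le n$, such that
\[
|b^l_j|+|\rho^l_i|+|\nabla_i\rho^l_i|+|\Delta_i\rho^l_i|+n\max_{k\ne i}\big(|\nabla_k\rho^l_i|+|\Delta_k\rho^l_i|\big)\le C .
\]
Moreover, whenever $l$ maximizes $\rho^l_i(x)$ over $\mathsf L$, we have at $x$, for all $\alpha\in(\R^d)^n$,
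\begin{equation}\label{eq:punish}
\frac12|\alpha^i|^2+f_i+\L^\alpha\rho^l_i\ge\oc-\frac\eps2-\frac Cn\sum_{j\ne i}|\alpha^j-b^l_j| .
\end{equation}
\end{lemma}
\begin{proof}
Let $\delta\in(0,1)$. We first find a smooth $\vartheta:\T^d\to[0,\delta^2]$ and $A>0$ such that
\begin{equation}\label{eq:lyap}
\tfrac12\Delta\vartheta(z)-A|\nabla\vartheta(z)|^2\le\delta-K|z| .
\end{equation}
Take a smooth $\vartheta_1:\T\to[0,\delta^2/d]$ whose only critical points are $0$ and $1/2$, with $\vartheta_1''(0)=0$ and $\vartheta_1''(1/2)\le-K$. At both points $\frac12\vartheta_1''+K|z|\le0$. By compactness, $\frac12\vartheta_1''-A|\vartheta_1'|^2+K|z|\le\delta/d$ everywhere for large $A$. Summing $\vartheta_1$ over the coordinates gives $\vartheta$.

Let $(\mu_l)_{l\in\mathsf L}$ be a finite $\delta$-net of $\mathcal P(\T^d)$. For large $n$, choose $\bar x^l\in(\T^d)^n$ with $\W_1(m_{\bar x^l},\mu_l)\le\delta$. Set
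\[
\rho^l_i(x)=\varphi(x_i)+\delta f(x_i,\mu_l)-\frac1n\sum_{j\ne i}\vartheta(x_j-\bar x^l_j),\qquad b^l_j(x)=-A\nabla\vartheta(x_j-\bar x^l_j).
\]
The stated bounds are clear. In the following, $C'$ depends only on $f$ and $d$. By \eqref{eq:phi},
\[
\frac12|\alpha^i|^2+\Big(\frac12\Delta_i+\alpha^i\cdot\nabla_i\Big)\rho^l_i\ge\frac12\Delta_i\rho^l_i-\frac12|\nabla_i\rho^l_i|^2\ge\oc-\bar f(x_i)-C'\delta .
\]
By \eqref{eq:lyap},
\[
f_i+\sum_{j\ne i}\Big(\frac12\Delta_j+b^l_j\cdot\nabla_j\Big)\rho^l_i\ge f_i+\frac Kn\sum_{j\ne i}|x_j-\bar x^l_j|-\delta\ge f(x_i,\mu_l)-C'\Big(\delta+\frac1n\Big).
\]
Since $0\le\vartheta\le\delta^2$, maximality of $l$ gives $f(x_i,\mu_l)\ge\max_{l'}f(x_i,\mu_{l'})-\delta\ge\bar f(x_i)-C'\delta$. Add the inequalities and take $\delta$ small. Replacing $b^l_j$ by $\alpha^j$ produces the last term of \eqref{eq:punish}.
\end{proof}

\subsection{The invariant set}

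We now work in the setting of Theorem \ref{th:folk}, and write $I=[c',c'']$. Choose $\eps\in(0,1)$, $\theta\in(\frac12,1)$ and a periodic drift $a$ such that
\begin{equation}\label{eq:param}
c(a)+3\eps\le c',\qquad c''+\frac\lambda\theta+4\eps\le\oc .
\end{equation}
Take $\chi_i$, $\rho^l_i$ and $b^l_j$ from the two lemmas, and let $C_0$ bound $|\chi_i|$ and $|\rho^l_i|$. Put
\[
y_-=\frac{c(a)+\eps}r,\qquad y_+=\frac{\oc-\eps}r .
\]
Two small parameters $\eta,\kappa\in(0,\frac12)$ will be fixed in Section \ref{se:bdry}. From here on, $C$ does not depend on $\eta$, $\kappa$ or $n$. The symbols $o(1)$ and $O(\cdot)$ refer to $n\to\infty$ with $\eta$ and $\kappa$ fixed, uniformly over the points considered. Note that $r\to0$.

\emph{A ceiling.} Take a smooth $\phi$ with $0\le\phi'\le1$, $\phi(u)=u+1$ for $u\le-2$, and $\phi(u)=0$ for $u\ge0$. Let $\psi(u)=\int_{-\infty}^ue^{\theta\phi}$. Then
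\begin{equation}\label{eq:psi}
\begin{gathered}
0<\psi'(u)\le1\wedge e^{\theta(u+1)},\qquad 0\le\psi''\le\theta\psi',\qquad \psi(u)\ge u,\\
\psi'=1\ \text{ on }[0,\infty),\qquad \psi\le6\psi'\ \text{ on }(-\infty,0].
\end{gathered}
\end{equation}
In particular, $\log\psi'$ is $1$-Lipschitz.

\emph{A floor.} We use a soft minimum in the form of an optimized certainty equivalent \cite{BT}. With $u_-=\max(-u,0)$, let $h(u)=\exp(\kappa^2u_-^2)-1$ and $H(u)=\int_u^\infty h$. For $z\in\R^n$ define
\[
M(z)=\max_{s\in\R}\Big\{s-\frac1n\sum_jH(z_j-s)\Big\}.
\]
This function is concave. The maximizer $s=s(z)$ is the unique solution of $\frac1n\sum_jh(z_j-s)=1$, and it is $C^1$ by the implicit function theorem. Put
\[
p_j=\frac1nh(z_j-s),\qquad q_j=\frac1nH''(z_j-s),\qquad \Lambda_n=\kappa^{-1}\sqrt{\log(1+n)} .
\]
Then $M$ is $C^2$, with $\partial_jM=p_j$ and $\sum_jp_j=1$. Since $h(z_j-s)\le n$ for all $j$,
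\begin{equation}\label{eq:softmin}
\min_jz_j\le M\le s\le\min_jz_j+\Lambda_n,\qquad\text{and}\qquad r\Lambda_n=o(1).
\end{equation}
Testing the maximum at $z+t\zeta$ with $s+t\omega$, and expanding at $t=0$, shows that
\begin{equation}\label{eq:hessM}
-\nabla^2M[\zeta,\zeta]\le\sum_jq_j(\zeta_j-\omega)^2\qquad\text{for all }\zeta\in\R^n,\ \omega\in\R .
\end{equation}
Finally, $p_j=q_j=0$ if $z_j\ge s$, and a direct computation gives, for $A\ge1$,
\begin{equation}\label{eq:pq}
h(z_j-s)\le A\quad\Longrightarrow\quad p_j\le\frac An,\qquad q_j\le\frac{8\kappa A^2}n .
\end{equation}

\emph{The set.} For $\bl=(l_1,\dots,l_n)\in\mathsf L^n$, let
\begin{equation}\label{eq:Phi}
\Phi_\bl(t,x,y)=\sum_{j=1}^n\psi(z^+_j-y_+)+\kappa\big(y_--M(z)\big),\qquad z_j=y_j-\chi_j(t,x),\quad z^+_j=y_j-\rho^{l_j}_j(x).
\end{equation}
Let $\Phi=\min_\bl\Phi_\bl$ and $\K=\{\Phi\le0\}$. Since $\psi$ is strictly increasing, $\Phi_\bl=\Phi$ exactly when each $l_j$ maximizes $\rho^l_j(x)$.

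On $\K$ we have $M\ge y_-$, and so $y_j\ge y_--\Lambda_n-C_0$ by \eqref{eq:softmin}. Using $\psi(u)\ge u$, we also get $y_j-C_0-y_+\le\kappa(y_j+C_0+\Lambda_n-y_-)$. Hence $\K$ is compact, and
\begin{equation}\label{eq:range}
c(a)+\eps-o(1)\le ry_j\le\oc-\eps+C\kappa+o(1)\qquad\text{on }\K .
\end{equation}

The hypothesis on $r\log n$ enters through the following observation. By \eqref{eq:param}, for large $n$,
\begin{equation}\label{eq:gap}
u\le\frac{c''}r+\Lambda_n+2C_0\quad\Longrightarrow\quad u-y_+\le-\frac{\log n}\theta-\frac{2\eps}r\quad\Longrightarrow\quad\psi'(u-y_+)\le\frac{\delta_n}n ,
\end{equation}
where $\delta_n=e^{1-\eps/r}=o(1)$. The main estimate is the following.

\begin{proposition}\label{pr:bdry}
There is $\kappa\in(0,\frac12)$ such that, for all large $n$, the function $\Phi_\bl$ has an inward matrix at every point where $\Phi_\bl=\Phi=0$.
\end{proposition}

We prove this in Section \ref{se:bdry}. The theorem follows quickly from it.

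\begin{proof}[Proof of Theorem \ref{th:folk}]
Let $y_i=j_i/r$, so that $ry\in I^n$. By \eqref{eq:gap} and \eqref{eq:psi}, the sum in \eqref{eq:Phi} is at most $6\delta_n$. By \eqref{eq:softmin} and \eqref{eq:param}, $M\ge y_-+2\eps/r-C_0$. Thus $(0,x,y)\in\K$ for all $x$, once $n$ is large. Now apply Lemma \ref{le:inv} and Proposition \ref{pr:bdry}.
\end{proof}

\section{Analysis of the boundary}\label{se:bdry}

Fix a point where $\Phi_\bl=\Phi=0$. We write $\Phi$ for $\Phi_\bl$, $\rho_j$ for $\rho^{l_j}_j$, and
\[
w_j=\psi'(z^+_j-y_+),\qquad w'_j=\psi''(z^+_j-y_+)\le\theta w_j,\qquad W=\sum_jw_j,\qquad \nu_j=\partial_{y_j}\Phi=w_j-\kappa p_j .
\]
By \eqref{eq:hessM}, the Hessian of $\Phi$ in $y$ satisfies
\begin{equation}\label{eq:hess}
0\le Q(\zeta):=\nabla^2_y\Phi[\zeta,\zeta]\le\sum_jw'_j\zeta_j^2+\kappa\sum_jq_j(\zeta_j-\omega)^2\qquad\text{for every }\omega\in\R .
\end{equation}
Since $|z_j-z^+_j|\le2C_0$ and $\log\psi'$ is nondecreasing and $1$-Lipschitz, we also have
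\begin{equation}\label{eq:order}
w_j\ge e^{-4C_0-(z_k-z_j)_+}\,w_k\qquad\text{for all }j,k .
\end{equation}

\subsection{Fines}

Useless effort by player $j$ lowers her continuation cost, but it must be motivated by volatility, which is costly when the boundary is curved. Both effects are quadratic in the effort. We say that player $j$ \emph{can be fined} if there is $\zeta\in\R^n$ with
\[
\nu\cdot\zeta=0,\qquad Q(\zeta)<\nu_j\zeta_j^2 .
\]

\begin{lemma}\label{le:fine}
If some player can be fined, then there is an inward matrix.
\end{lemma}
\begin{proof}
Since $Q\ge0$, we have $\nu_j>0$. So $\nu\ne0$, and some matrix $Z$ satisfies $\V^Z_k\Phi=0$ for all $k$. Fix a unit vector $v\in\R^d$, and add $R\zeta_iv$ to $Z^{ij}$ for every $i$. This does not change any $\V^Z_k\Phi$. The new value of $\A^Z\Phi$ is a quadratic polynomial in $R$ with leading coefficient $\frac12(Q(\zeta)-\nu_j\zeta_j^2)<0$. Take $R$ large.
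\end{proof}

Only two kinds of boundary point are left.

\begin{lemma}\label{le:cases}
For large $n$, if no player can be fined, then one of the following holds.
\begin{enumerate}[\upshape(i)]
\item $w_j\le\delta_n/n$ for all $j$.
\item There is $i$ with $w_i=1$ and $w'_i=p_i=q_i=0$, and $w_j\le C\kappa/n$ for all $j\ne i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal B=\{j:z_j<s\}$, so that $p$ and $q$ vanish outside $\mathcal B$. Let $\mathbf e_j$ be the coordinate vectors of $\R^n$, and let $R\ge4$ be a constant to be chosen in Case 2.

\emph{Case 1: $M\le c''/r$.} For $k\in\mathcal B$, \eqref{eq:softmin} gives $z^+_k\le c''/r+\Lambda_n+2C_0$. So $w_k\le\delta_n/n$ by \eqref{eq:gap}. If $\mathcal B$ contains every player, then (i) holds. Otherwise take $j\notin\mathcal B$, and set
\[
\zeta=\mathbf e_j+\omega\sum_{k\in\mathcal B}\mathbf e_k,\qquad \omega=\frac{w_j}{\kappa-\sum_{k\in\mathcal B}w_k}\in\Big(0,\frac{2w_j}\kappa\Big].
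\]
Then $\nu\cdot\zeta=0$. With this $\omega$, the second sum in \eqref{eq:hess} vanishes, and
\[
Q(\zeta)\le\theta w_j+\omega^2\delta_n\le(\theta+4\delta_n/\kappa^2)w_j<w_j=\nu_j\zeta_j^2 .
\]
So $j$ can be fined, a contradiction.

\emph{Case 2: $W\ge R$.} Let $j$ maximize $z_j$. Then $h(z_j-s)\le1$, and \eqref{eq:order} gives $w_j\ge e^{-4C_0}R/n$. Hence $p_j+q_j\le Cw_j/R$ by \eqref{eq:pq}, and $\nu_j>0$ for large $R$. Set
\[
\zeta=\mathbf e_j-\omega\sum_k\mathbf e_k,\qquad \omega=\frac{\nu_j}{W-\kappa}\le\frac{2w_j}W\le\frac2R .
\]
Then $\nu\cdot\zeta=0$. Applying \eqref{eq:hess} with $-\omega$,
\[
Q(\zeta)\le\theta w_j+\omega^2W+\kappa q_j\le\Big(\theta+\frac CR\Big)w_j,\qquad \nu_j\zeta_j^2\ge\Big(1-\frac CR\Big)w_j .
\]
Since $\theta<1$, we can fix $R$ so that $j$ can be fined. This case is therefore excluded.

\emph{Case 3: $M>c''/r$ and $W<R$.} Since $\Phi=0$, we have $\sum_j\psi(z^+_j-y_+)=\kappa(M-y_-)\ge2\kappa\eps/r$. By \eqref{eq:psi}, the indices with $z^+_j\le y_+$ contribute at most $6R$ to this sum. So for large $n$ there is $i$ with $z^+_i>y_+$, and then $w_i=1$ and $w'_i=0$.

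If $i$ were in $\mathcal B$, then \eqref{eq:softmin} would give $z_k\ge z_i-\Lambda_n$ for all $k$. By \eqref{eq:order} we would have $W\ge ne^{-4C_0-\Lambda_n}$, which exceeds $R$ for large $n$. Hence $p_i=q_i=0$ and $\nu_i=1$.

Let $j$ maximize $z_j$ over $j\ne i$. Then $h(z_j-s)\le n/(n-1)\le2$, so $p_j+q_j\le C/n$. The vector $\zeta=\mathbf e_j-\nu_j\mathbf e_i$ satisfies $\nu\cdot\zeta=0$ and $Q(\zeta)\le\theta w_j+\kappa q_j$. As $j$ cannot be fined,
\[
(1-\theta)w_j\le\kappa(p_j+q_j)\le C\kappa/n .
\]
By \eqref{eq:order}, $w_k\le C\kappa/n$ for every $k\ne i$. This is (ii).
\end{proof}

\subsection{Proof of Proposition \ref{pr:bdry}}

It remains to find an inward matrix in cases (i) and (ii). In case (i) the players will follow the drift $a$. In case (ii) they will punish player $i$. In both cases we excuse the players who are closest to the floor:
\[
\mathcal E=\{j:h(z_j-s)>1/\eta\}.
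\]
By Markov's inequality and \eqref{eq:pq},
\begin{equation}\label{eq:exempt}
|\mathcal E|\le\eta n,\qquad p_j\le\frac1{\eta n}\quad\text{and}\quad q_j\le\frac{8\kappa}{\eta^2n}\quad\text{for }j\notin\mathcal E .
\end{equation}

We specify $Z$ through the volatilities $\zeta^{kj}=Z^{kj}-\nabla_j\chi_k$ of $z_k$. Then $\alpha^j=-\nabla_j\chi_j-\zeta^{jj}$. The volatilities of $z^+_k$ are $\zeta^{kj}+\Gamma^{kj}$, where $\Gamma^{kj}=\nabla_j\chi_k-\nabla_j\rho_k$ satisfies $|\Gamma^{kk}|\le C$ and $|\Gamma^{kj}|\le C/n$ for $j\ne k$. By Lemma \ref{le:coop}, the drifts of $z_k$ and $z^+_k$ are
\begin{align}
d_k&=ry_k-c_n+\frac12|a_k+\nabla_k\chi_k|^2-\frac12|\zeta^{kk}|^2-\sum_{j\ne k}(\alpha^j-a_j)\cdot\nabla_j\chi_k,\label{eq:dk}\\
d^+_k&=ry_k-\frac12|\alpha^k|^2-f_k-\L^\alpha\rho_k .\label{eq:dkplus}
\end{align}
Both are bounded by $C$ whenever $\max_j|\alpha^j|\le C$. The chain rule and \eqref{eq:hessM} give, for any vectors $\omega_1,\dots,\omega_n\in\R^d$,
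\begin{align}
\V^Z_j\Phi&=\sum_k\nu_k\zeta^{kj}+\sum_kw_k\Gamma^{kj},\label{eq:V}\\
\A^Z\Phi&\le\sum_kw_k\Big(d^+_k+\frac{w'_k}{2w_k}\sum_j|\zeta^{kj}+\Gamma^{kj}|^2\Big)-\kappa\sum_kp_kd_k+\frac\kappa2\sum_{k,j}q_k|\zeta^{kj}-\omega_j|^2 .\label{eq:A}
\end{align}

\emph{Case (i).} Here $\sum_k\nu_k=W-\kappa\le-\kappa/2$, so $\nu\ne0$. Put $\beta_j=-(a_j+\nabla_j\chi_j)$ for $j\notin\mathcal E$ and $\beta_j=0$ for $j\in\mathcal E$. Set
\[
\zeta^{kj}=\beta_j1_{k=j}+\omega_j,\qquad \omega_j=\frac1{\kappa-W}\Big(\nu_j\beta_j+\sum_kw_k\Gamma^{kj}\Big).
\]
Then \eqref{eq:V} vanishes, and $\omega_j=O(1/n)$ by (i) and \eqref{eq:exempt}. Thus all the $\alpha^j$ are bounded by $C$, and $\alpha^j=a_j+O(1/n)$ for $j\notin\mathcal E$. From \eqref{eq:dk} and \eqref{eq:range},
\[
d_k\ge ry_k-c_n-C\eta-o(1)\ge\eps-C\eta-o(1)\qquad\text{for all }k .
\]
The first sum in \eqref{eq:A} is at most $CW\le C\delta_n$. The last sum equals $\sum_{j\notin\mathcal E}q_j|\beta_j|^2\le C\kappa/\eta^2$. Therefore
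\begin{equation}\label{eq:casei}
\A^Z\Phi\le-\kappa\Big(\eps-C\eta-\frac{C\kappa}{\eta^2}\Big)+o(1).
\end{equation}

\emph{Case (ii).} Here $\nu_i=1$ and $i\notin\mathcal E$. For $k\ne i$, set $\zeta^{kj}=0$ when $j\ne k$, and
\[
\zeta^{kk}=-(b^{l_i}_k+\nabla_k\chi_k)\quad\text{if }k\notin\mathcal E,\qquad \zeta^{kk}=0\quad\text{if }k\in\mathcal E .
\]
Choose the remaining row $(\zeta^{ij})_j$ so that \eqref{eq:V} vanishes. In particular $\zeta^{ii}=-\sum_kw_k\Gamma^{ki}$ is bounded by $C$. So all the $\alpha^j$ are bounded by $C$, and $\alpha^j=b^{l_i}_j$ for $j\notin\mathcal E\cup\{i\}$. Since $l_i$ is a maximizer, \eqref{eq:punish} applies. With \eqref{eq:dkplus} and \eqref{eq:range} it gives
\[
d^+_i\le ry_i-\oc+\frac\eps2+C\eta\le-\frac\eps2+C\eta+C\kappa+o(1).
\]
Use \eqref{eq:A} with $\omega_j=0$. Row $i$ contributes only $d^+_i$, because $w_i=1$ and $w'_i=p_i=q_i=0$. The other rows contribute at most $C\sum_{k\ne i}w_k\le C\kappa$ to the first term, $C\kappa$ to the second, and $C\kappa^2/\eta^2$ to the third. Therefore
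\begin{equation}\label{eq:caseii}
\A^Z\Phi\le-\frac\eps2+C\eta+\frac{C\kappa}{\eta^2}+o(1).
\end{equation}

Choose $\eta$ with $C\eta\le\eps/8$, and then $\kappa$ with $C\kappa/\eta^2\le\eps/8$. For large $n$, both \eqref{eq:casei} and \eqref{eq:caseii} are negative. Together with Lemmas \ref{le:fine} and \ref{le:cases}, this proves the proposition. \qed

\appendix

\section{Proof of Lemma \ref{le:outsider}}\label{ap:outsider}

Let $g_t=f(\cdot,m^n_t)$, and let $(P_s)$ be the semigroup generated by $\frac12\Delta$. We first solve, for fixed $T$,
\begin{equation}\label{eq:mild}
u_t=\E_t\int_t^Te^{-r(s-t)}P_{s-t}\Big(g_s-\frac12|\nabla u_s|^2\Big)ds .
\end{equation}
All norms below include an essential supremum over time and histories.

\emph{Local solution and regularity.} Since $\|\nabla P_s\phi\|_\infty\le Cs^{-1/2}\|\phi\|_\infty$, the contraction principle extends a solution backward over an interval whose length depends only on the current bound on $|\nabla u|$. On the torus we also have, for $k=0,\frac12,1,\frac32,\dots$,
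\[
\|\nabla P_s\phi\|_{C^{k+1/2}}\le C_ks^{-3/4}e^{-cs}\|\phi\|_{C^k}.
\]
By induction in \eqref{eq:mild}, a bound on $\Lambda=\|\nabla u\|_\infty$ gives bounds on every $\|\nabla u\|_{C^k}$, independent of $r$ and $T$.

Reading \eqref{eq:mild} in Fourier coefficients, we see that $u$ is a semimartingale with drift
\[
F=ru-\tfrac12\Delta u+\tfrac12|\nabla u|^2-g .
\]
Let $\xi$ be the outsider's state under a bounded control $\beta$, started from $z$ at time $t$. Apply the product rule to each Fourier mode of $u_s(\xi_s)$ and sum. Since $B^0$ is independent of $X$, this gives, for $t\le t'\le T$,
\begin{equation}\label{eq:verifu}
u_t(z)=\E_t\bigg[\int_t^{t'}e^{-r(s-t)}\Big(\frac12|\beta_s|^2+g_s(\xi_s)-\frac12|\beta_s+\nabla u_s(\xi_s)|^2\Big)ds+e^{-r(t'-t)}u_{t'}(\xi_{t'})\bigg].
\end{equation}
So $u$ is the value of the outsider's problem with horizon $T$, and $-\nabla u$ is an optimal feedback.

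\emph{The gradient bound.} Let $\beta^*$ be optimal from $(t,z)$, and put $t'=(t+1)\wedge T$. Compare $\beta^*$ with the zero control in \eqref{eq:verifu}. The oscillation of $u_{t'}$ is at most $C\Lambda$, so $\E_t\int_t^{t'}|\beta^*_s|^2ds\le C(1+\Lambda)$. Starting from $z+\zeta$, use the control $\beta^*-\zeta$ on $[t,t']$. The two trajectories meet at time $t+1$, unless the horizon comes first. Hence
\[
u_t(z+\zeta)-u_t(z)\le|\zeta|\,\E_t\int_t^{t'}|\beta^*_s|\,ds+\frac12|\zeta|^2+C|\zeta| .
\]
It follows that $\Lambda\le C\sqrt{1+\Lambda}$, so $\Lambda\le C$. The solution therefore exists on all of $[0,T]$.

\emph{Infinite horizon.} By \eqref{eq:verifu}, we have $0\le ru\le\|f\|_\infty$, and the solutions for horizons $T<T'$ differ at time $t$ by at most $\|f\|_\infty e^{-r(T-t)}/r$. By interpolation, they converge in every $C^k$ as $T\to\infty$. The limit has drift $F$ and satisfies \eqref{eq:verifu}. So it equals \eqref{eq:outsider}, with optimal feedback $-\nabla u$.

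\emph{The martingale part.} For $k\in\mathbb Z^d$, martingale representation gives $d\hat u(k)=\hat F(k)\,dt+\sum_j\hat v^j(k)\cdot dB^j$. For every $p$ we have $r|\hat u(k)|+|\hat F(k)|\le C_p(1+|k|)^{-p}$. It\^o's formula for $e^{-rt}|\hat u_t(k)|^2$ then yields
\[
\E_t\int_t^\infty e^{-r(s-t)}\sum_j|\hat v^j_s(k)|^2ds\le\frac{C_p}{r^2}(1+|k|)^{-2p}.
\]
Summing over $k$ and using the Sobolev embedding proves \eqref{eq:influence}. These bounds also allow us to sum the product rule over the Fourier modes of $u_t(X^i_t)$, which gives \eqref{eq:wentzell}. The term $\dv v^i$ is the covariation between $u$ and $X^i$. \qed

\section{The lower bound on the social cost}\label{ap:social}

We prove \eqref{eq:block} by turning each typical realization of the $n$-player system into a competitor in \eqref{eq:uc}. We take $t=0$; the conditional statement has the same proof. Write
\[
\ell_s=\frac1n\sum_i\frac12|\alpha^i_s|^2+\int f(\cdot,m^n_s)\,dm^n_s
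\]
for the average running cost. By (A), the map $m\mapsto\int f(\cdot,m)\,dm$ is $\W_1$-Lipschitz.

Fix $\delta\in(0,\frac12)$ and a smooth, strictly positive probability density $G$ on $\T^d$ with $\int|z|G(z)\,dz\le\delta$. Define
\[
\nu_s=G*m^n_s,\qquad j_s=\frac1n\sum_i\alpha^i_s\,G(\cdot-X^i_s),\qquad N_s=-\frac1n\sum_i\int_0^s\nabla G(\cdot-X^i_{s'})\cdot dB^i_{s'} .
\]
By It\^o's formula, $\mu=\nu-N$ solves, pathwise,
\begin{equation}\label{eq:FP}
\partial_s\mu=\tfrac12\Delta\mu-\dv\mathsf j,\qquad \mathsf j=j-\tfrac12\nabla N .
\end{equation}
Let $\Omega_n$ be the event that $\sup_{s\le T}\|N_s\|_{C^1}\le\delta\min G$. Doob's inequality in a Sobolev space of high order gives $\P(\Omega_n^c)\le C_\delta T/n$, whatever the strategies.

On $\Omega_n$, each $\mu_s$ is a probability density with $|\mu_s-\nu_s|\le\delta\nu_s$, and $|\nabla N_s|\le\delta\nu_s$. In particular, $\W_1(\mu_s,m^n_s)\le C\delta$. By Cauchy--Schwarz, $\int|j_s|^2/\nu_s\le\frac1n\sum_i|\alpha^i_s|^2$. Hence
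\[
\int\Big(\frac{|\mathsf j_s|^2}{2\mu_s}+f(\cdot,\mu_s)\mu_s\Big)dz\le(1+4\delta)\ell_s+C\delta .
\]

We close this path into a loop. On $[T,T+1]$, interpolate linearly from $\mu_T$ to $\mu_0$, with flux $\mathsf j=\frac12\nabla\mu-\nabla\Delta^{-1}(\mu_0-\mu_T)$. The Fokker--Planck equation in \eqref{eq:FP} still holds. Both endpoints are bounded in $C^1$ and bounded below in terms of $\delta$ alone, so this piece costs at most $C_\delta$. Extend periodically and mollify in $(s,z)$. This preserves the equation and changes the cost arbitrarily little. The drift $a=\mathsf j/\mu$ is now admissible in \eqref{eq:uc}, so on $\Omega_n$,
\[
(T+1)\uc\le(1+4\delta)\int_0^T\ell_s\,ds+C\delta T+C_\delta .
\]
Since $\ell\ge0$ on $\Omega_n^c$, we obtain \eqref{eq:block} by choosing $\delta$ small, then $T$ large, and then $n_0$ large. \qed

\end{document}
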